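\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.3cm]{geometry}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\cI}{\mathcal{I}}
\renewcommand{\hat}{\widehat}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{assumption}{Assumption}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\title{\bf Derivative-Free Uniform Confidence Bands for Grenander-Type Estimators with Polynomial Coverage Error}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study simultaneous inference on a monotone function based on its Grenander-type (isotonic) estimator.
The supremum error of this estimator has a known Gumbel limit, but that result gives no rate and involves the unknown derivative, and the construction of confidence bands from it has been left open.
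We prove an anti-concentration inequality for convex minorants of Brownian motion whose constant does not depend on the length of the domain.
In isotonic regression, it gives a Gaussian approximation with error $O(n^{-1/3}(\log n)^{4/3})$ simultaneously over all bands, for every monotone Lipschitz function, and the power $n^{-1/3}$ is sharp.
For smooth strictly monotone functions, we obtain the same rate for the distribution of the supremum error and for the coverage of a new band that needs no pointwise derivative estimate.
The method covers current status data and, at a slower polynomial rate, the Grenander density estimator and doubly robust dose-response estimation.
\end{abstract}

\section{Introduction}

Monotonicity is a convenient restriction that allows a curve to be estimated without a bandwidth.
The resulting Grenander-type estimator is the slope of the greatest convex minorant of a cumulative sum.
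Examples include isotonic regression and the maximum likelihood estimators for a decreasing density and for current status data.
Groeneboom and Jongbloed (2014) survey the pointwise theory, which is by now well developed.

Many empirical questions, however, concern the whole curve.
Consider a serological survey that records each person's age and whether he or she has ever been infected.
A health authority may wish to target all ages at which prevalence is significantly below a threshold.
Pointwise intervals do not control the error of such a decision, and a conservative band may identify too few ages.
What is needed is a uniform band whose coverage is close to its nominal level.

In this paper, we construct such a band from the Grenander-type estimator and bound its coverage error.
The procedure has three steps.
We first compute the estimator and a variance estimate.
We then estimate a single number, the effective length of the domain, and read the critical value from a distribution that is the same for all models.
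Finally, we take an envelope of horizontal and vertical translates of the estimator, which adjusts the band to the local slope without estimating it.

We establish two kinds of approximation results.
First, the probability that the isotonic estimator lies in an \emph{arbitrary} band differs from its Gaussian counterpart by $O(n^{-1/3}(\log n)^{4/3})$.
This needs neither differentiability nor strict monotonicity.
Second, for smooth strictly monotone functions, the standardized supremum error is equally close in Kolmogorov distance to the supremum of a stationary process.
The coverage error of our band is then of the same order.

The main difficulty is that the slope of a convex minorant is not a Lipschitz function of the cumulative sum.
A perturbation of size $\varepsilon$ can move the supremum error by $\sqrt{\varepsilon}$, so a direct use of strong approximation stops at $n^{-1/6}$.
We work instead with a Lipschitz ``margin'' whose sign decides whether a band is crossed.
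By scanning the domain from right to left, we reduce the supremum of the margin to its value at one stopping time.

\paragraph{Related Literature.}
Kosorok (2008) singled out uniform bands for the Grenander estimator as an open problem, and Groeneboom and Hendrickx (2017) raised the question for current status data.
The closest work is Durot, Kulikov and Lopuha\"a (2012).
Building on Hooghiemstra and Lopuha\"a (1998), they proved a Gumbel limit for the supremum error after normalization by the unknown derivative.
They gave no rate and deferred the construction of a band.
We use their embedding framework, in a local form, and the switch relation of Groeneboom (1985).

Han and Kato (2022) obtained Berry--Esseen bounds of order $n^{-1/3}$, up to logarithms, for isotonic regression \emph{at one point}.
Their key tool is an anti-concentration bound for the maximum of Brownian motion with drift, and the last step of our proof of Theorem \ref{thm:anti} is a bound of that kind.
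What is new is the reduction of a continuum of locations to this situation at no cost.
The strategy of replacing an extreme value limit by coupling and anti-concentration is due to Chernozhukov, Chetverikov and Kato (2014).
Their inequality concerns suprema of Gaussian processes and does not cover our statistic.

Other bands for monotone functions are given by D\"umbgen (2003), Yang and Barber (2019), D\"umbgen and L\"uthi (2022) and, for dose-response curves, Doss and VandenBerg (2026).
These bands are valid over much larger classes than ours, but they are not calibrated to be exact for strictly increasing functions.
The shape of our band follows Yang and Barber (2019), who optimize local averages of the isotonic fit over the window length.
We use the fit itself, which makes the coverage event match the standardized supremum error.
For pointwise inference without derivative estimation, see Banerjee and Wellner (2001), Deng, Han and Zhang (2021) and Doss (2025).

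\paragraph{Paper Organization.}
Section \ref{sec:setup} describes the framework and the band, and Section \ref{sec:illustration} spells them out for regression.
Section \ref{sec:main} states the general theorems, which Section \ref{sec:models} applies to three models.
All proofs are in the appendices.

\section{Setup and Roadmap}\label{sec:setup}

For a continuous function $F$ on an interval, let $D_F$ be the left derivative of its greatest convex minorant.
We observe a continuous random function $F_n$ on $[0,1]$ that estimates the primitive of a bounded nondecreasing function $\theta$, which may depend on $n$.
The Grenander-type estimator is $\hat\theta:=D_{F_n}$.
Fix $\cI=[t_0,t_1]\subset(0,1)$ with $t_0<t_1$ and $\alpha\in(0,1)$, and write
\[
\ell_n:=(\log n)^{1/3},\qquad r_n:=n^{-1/3}\ell_n .
\]

\begin{assumption}[Gaussian Embedding]\label{as:embed}
There are a function $v:[0,1]\to[1/C_0,C_0]$ and, on a suitable probability space, a standard Brownian motion $W$ such that $F_n=X_n+R_n$, where
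\[
X_n(t):=\int_0^t\theta(s)\,ds+n^{-1/2}W\Big(\int_0^t v(s)\,ds\Big).
\]
\end{assumption}

Conditions on the remainder $R_n$ are imposed below.
Throughout, $C$ and the constants in $O(\cdot)$ depend only on $C_0$, $\cI$, $\alpha$ and the H\"older exponent $\gamma$ introduced later.
Theorems \ref{thm:bands}--\ref{thm:models} hold for all $n\ge n_0$, where $n_0$ depends on the same quantities.

Our reference distribution comes from the stationary process underlying Chernoff's law (Groeneboom, 1989).
For a two-sided standard Brownian motion $B$, let
\begin{equation}\label{eq:Pi}
X_0(y):=\frac{y^2}{2}+B(y),\qquad \zeta(y):=D_{X_0}(y)-y,\qquad
\Pi(u;L):=\bP\Big(\sup_{0\le y\le L}|\zeta(y)|\le u\Big).
\end{equation}
If $\theta$ has slope $b(t)$, the local scale of the estimation error and the \emph{effective length} of $\cI$ are
\[
\sigma_n(t):=\Big(\frac{v(t)b(t)}{n}\Big)^{1/3},\qquad
L_n:=\int_{\cI}\Big(\frac{n\,b(t)^2}{v(t)}\Big)^{1/3}dt .
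\]
We will show that $S_n:=\sup_{t\in\cI}|\hat\theta(t)-\theta(t)|/\sigma_n(t)$ has approximately the distribution function $\Pi(\cdot;L_n)$.

Given a variance estimator $\hat v$ and a critical value $\hat c$, the proposed band is
\begin{equation}\label{eq:band}
\begin{split}
\hat\theta^{\,\mathrm{lo}}(t)&:=\sup_{s\in\cI,\ s<t}\Big\{\hat\theta(s)-\hat c\sqrt{\frac{\hat v(s)}{n(t-s)}}\Big\},\\
\hat\theta^{\,\mathrm{up}}(t)&:=\inf_{s\in\cI,\ s>t}\Big\{\hat\theta(s)+\hat c\sqrt{\frac{\hat v(s)}{n(s-t)}}\Big\},
\end{split}
\end{equation}
for $t\in[0,1]$, with $\sup\emptyset=-\infty$ and $\inf\emptyset=\infty$.
The slope does not appear in \eqref{eq:band}.
Nevertheless, the band covers $\theta$ essentially when $S_n\le3(\hat c/2)^{2/3}$, because for $c\ge0$
\begin{equation}\label{eq:identity}
\inf_{\delta>0}\Big\{b\delta+c\sqrt{\frac{v}{n\delta}}\Big\}=3\Big(\frac c2\Big)^{2/3}\Big(\frac{vb}{n}\Big)^{1/3}.
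\end{equation}

\section{Illustration}\label{sec:illustration}

Let $(Z_i,Y_i)$, $i=1,\dots,n$, be i.i.d.\ with $Z_i\in[0,1]$ and $f(z):=\bE[Y_i\mid Z_i=z]$ nondecreasing.
In the survey above, $Z_i$ is age, $Y_i$ indicates past infection, and $f$ is the distribution function of the age at infection.

Sort the observations by $Z_i$, and let $F_n$ interpolate the points $(j/n,\ n^{-1}\sum_{i\le j}Y_{(i)})$, $j=0,\dots,n$, linearly.
Then $\hat\theta(i/n)$ is the isotonic fit at $Z_{(i)}$.
Conditionally on the design, the target is $\theta(t)=f(Z_{(i)})$ for $t\in J_i:=((i-1)/n,\ i/n]$, where we add $0$ to $J_1$.
We take $\hat v(t)$ to be the average of the squared residuals $(Y_{(i)}-\hat\theta(i/n))^2$ over $|i/n-t|\le r_n$.

On the original scale, the band is
\begin{equation}\label{eq:original}
\max_{i:\,Z_{(i)}\le z}\ \sup_{t\in J_i}\hat\theta^{\,\mathrm{lo}}(t)\ \le\ f(z)\ \le\ \min_{i:\,Z_{(i)}\ge z}\ \inf_{t\in J_i}\hat\theta^{\,\mathrm{up}}(t).
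\end{equation}
Since $f$ is monotone, \eqref{eq:original} holds for all $z$ exactly when \eqref{eq:band} covers $\theta$ at all $t$.

\section{Inference for Monotone Functions}\label{sec:main}

\subsection{Gaussian approximation}

For a location $t$ and a slope $a$, define the \emph{margin}
\[
m_F(t,a):=\min_{s\ge t}\{F(s)-as\}-\min_{s\le t}\{F(s)-as\}.
\]
A positive margin implies $D_F(t)>a$, and a negative margin implies $D_F(t)<a$ (Lemma \ref{lem:switch}).
The next inequality is the basis of all our results.

\begin{theorem}\label{thm:anti}
Let $X$ be a continuous Gaussian process on an interval $J$ with independent increments.
Suppose that its mean has a nondecreasing derivative $\vartheta$ and that $\mathrm{Var}(X(s')-X(s))\ge\nu(s'-s)$ for $s<s'$, where $\nu>0$.
Assume that $J$ is compact, or that $J=\bR$ and $X(s)/|s|\to\infty$ a.s.\ as $|s|\to\infty$.
Let $y_0\le y_1$ and $w>0$ satisfy $[y_0-2w,y_1+2w]\subset J$, and let $a$ be a nondecreasing function on $[y_0,y_1]$ with
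\[
\vartheta(t+2w)-\kappa\le a(t)\le\vartheta(t-2w)+\kappa .
\]
If $M$ is the supremum or the infimum of $m_X(t,a(t))$ over $t\in[y_0,y_1]$, then for every $\varepsilon>0$,
\[
\bP(|M|\le\varepsilon)\le4\varepsilon\Big(\frac{\kappa}{\nu}+\frac1{\sqrt{\nu w}}\Big).
\]
\end{theorem}

The bound does not involve $y_1-y_0$, and $a$ need not be continuous.
We first use it to compare $\hat\theta$ with its Gaussian counterpart $\hat\theta^\circ:=D_{X_n}$.

\begin{assumption}[Lipschitz Target]\label{as:lip}
For all $t\in[0,1-r_n]$, $\theta(t+r_n)-\theta(t)\le C_0r_n$.
With probability at least $1-\pi_n$, $\sup_t|R_n(t)|\le C_0(\log n)/n$.
\end{assumption}

\begin{theorem}\label{thm:bands}
Under Assumptions \ref{as:embed} and \ref{as:lip},
\[
\sup_{\underline a,\,\overline a}\Big|\bP\big(\underline a\le\hat\theta\le\overline a\text{ on }\cI\big)-\bP\big(\underline a\le\hat\theta^\circ\le\overline a\text{ on }\cI\big)\Big|
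\le C\big\{n^{-1/3}(\log n)^{4/3}+\pi_n\big\},
\]
where the supremum is over all functions $\underline a,\overline a:\cI\to[-\infty,\infty]$.
\end{theorem}

\begin{remark}\label{rem:sharp}
The power $n^{-1/3}$ in Theorem \ref{thm:bands} cannot be improved.
Appendix \ref{app:sharp} gives a binary regression with $\pi_n=O(1/n)$ in which the left-hand side is at least a constant times $n^{-1/3}$.
\end{remark}

\subsection{Uniform inference}

\subsubsection{Critical value}

Divide $\cI$ into $k:=\lceil r_n^{-1/2}\rceil$ cells of equal length $H$, with endpoints $\tau_0<\dots<\tau_k$.
Let $\hat v_j$ be the average of $\hat v$ over the $j$th cell, and estimate the effective length by
\[
\hat L:=\sum_{j=1}^k\Big(\frac{nH\,\{\hat\theta(\tau_j)-\hat\theta(\tau_{j-1})\}^2}{\hat v_j}\Big)^{1/3}.
\]
With $u_\alpha(L):=\inf\{u:\Pi(u;L)\ge1-\alpha\}$, we set
\[
\hat u:=u_\alpha(\hat L),\qquad \hat c:=2(\hat u/3)^{3/2}.
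\]
The function $u_\alpha$ does not depend on the model and can be tabulated once by simulation.
We treat it as known.
The choice of $k$ depends only on $n$.

\subsubsection{Theoretical justifications}

The following conditions involve an exponent $\gamma\in(0,1]$ and a tolerance $\rho_n\in[r_n^\gamma,\ 1/\log n]$.

\begin{assumption}[Local Regularity]\label{as:local}
\hfill
\begin{enumerate}[(i)]
\item There is a function $b:[0,1]\to[1/C_0,C_0]$ such that $b$ and $v$ are $\gamma$-H\"older with constant $C_0$.
The function $e(t):=\theta(t)-\int_0^tb$ satisfies $|e(t)-e(s)|\le C_0r_n$ for all $s,t$, and $|e(t)-e(s)|\le C_0\rho_nr_n$ for $|t-s|\le r_n$.
\item With probability at least $1-\pi_n$, $|R_n(t)-R_n(s)|\le C_0\rho_nr_n^2$ whenever $|t-s|\le r_n$.
\end{enumerate}
\end{assumption}

\begin{assumption}[Variance Estimation]\label{as:var}
With probability at least $1-\pi_n$, $\sup_{\cI}|\hat v/v-1|\le C_0\rho_n$.
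\end{assumption}

If $\theta$ has a positive H\"older derivative, we take $b=\theta'$, and $e$ is constant.
The slack in (i) accommodates the step functions of Section \ref{sec:illustration}.

The next theorem is a Berry--Esseen bound for the supremum error.

\begin{theorem}\label{thm:sup}
Under Assumptions \ref{as:embed} and \ref{as:local},
\[
\sup_{u\in\bR}\big|\bP(S_n\le u)-\Pi(u;L_n)\big|\le C(\rho_n\log n+\pi_n).
\]
\end{theorem}

Our main result transfers this rate to the feasible band.

\begin{theorem}\label{thm:cover}
Suppose that Assumptions \ref{as:embed}, \ref{as:local} and \ref{as:var} hold. Then
\begin{equation}\label{eq:cover}
\Big|\bP\big(\hat\theta^{\,\mathrm{lo}}(t)\le\theta(t)\le\hat\theta^{\,\mathrm{up}}(t)\text{ for all }t\in[0,1]\big)-(1-\alpha)\Big|\le C(\rho_n\log n+\pi_n).
\end{equation}
With probability at least $1-C(\pi_n+1/n)$, the width of the band is at most $Cr_n$ throughout $[t_0+r_n,t_1-r_n]$.
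If, in addition, an estimator $\hat b$ satisfies $\sup_\cI|\hat b/b-1|\le C_0\rho_n$ with probability at least $1-\pi_n$, then the bound \eqref{eq:cover} also holds for the coverage of $\hat\theta\pm\hat u\,(\hat v\hat b/n)^{1/3}$ on $\cI$.
\end{theorem}

\begin{remark}
The width $r_n$ is the exact order of the supremum error of $\hat\theta$ (Durot et al., 2012).
The band $\hat\theta\pm\hat u(\hat v\hat b/n)^{1/3}$ has the form they suggested, and our bound for it is limited by the rate of $\hat b$.
The band \eqref{eq:band} avoids this limitation because it needs only the integral $L_n$, in which first-order estimation errors cancel by summation by parts.
\end{remark}

\begin{remark}
Theorem \ref{thm:cover} is uniform over the class described by its assumptions.
We make no coverage claim for functions with flat parts or jumps, for which the conservative bands cited in the introduction remain appropriate.
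We also do not claim that \eqref{eq:cover} is sharp, since the two sides of the band may produce further cancellation.
\end{remark}

\section{Inference in Specific Models}\label{sec:models}

\begin{assumption}[Regression]\label{as:reg}
In the setting of Section \ref{sec:illustration}, the density $p$ of $Z_i$, the derivative $f'$, and $\omega^2(z):=\mathrm{Var}(Y_i\mid Z_i=z)$ take values in $[1/C_0,C_0]$ and are $\gamma$-H\"older with constant $C_0$.
Moreover, $\bE[\exp(|Y_i-f(Z_i)|/C_0)\mid Z_i]\le C_0$.
\end{assumption}

This includes current status data when $f$ stays away from $0$ and $1$ on the range of inspection times used.

For density estimation, let $Z_1,\dots,Z_n$ be i.i.d.\ with a decreasing density $f$ on $[0,1]$.
Take $-F_n$ to be the linear interpolation of $(0,0)$, $(Z_{(i)},i/n)$ for $i\le n$, and $(1,1)$.
Then $\theta=-f$ and $-\hat\theta$ is the Grenander estimator, and we set $\hat v=-\hat\theta$.

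For a dose-response curve, let $Z$ be the dose, $Q$ the confounders, and $f(z):=\bE[\mu_0(z,Q)]$ with $\mu_0(z,q):=\bE[Y\mid Z=z,Q=q]$.
Kennedy et al.\ (2017) introduced the pseudo-outcome
\[
\xi:=\frac{Y-\mu(Z,Q)}{g(Z,Q)}+\int\mu(Z,q)\,dP_Q(q).
\]
It satisfies $\bE[\xi\mid Z]=f(Z)$ if $\mu=\mu_0$ or if $g(z,q)$ is the ratio of the conditional to the marginal density of the dose.
Following Westling, Gilbert and Carone (2020), we apply isotonic regression to estimated pseudo-outcomes $\hat\xi_i$, which replace $Y_i$ in Section \ref{sec:illustration}.

\begin{theorem}\label{thm:models}
Let $\Delta_n$ be the absolute difference between $1-\alpha$ and the simultaneous coverage probability of our band for $f$, and let $\gamma':=\min(\gamma,1/2)$.
\begin{enumerate}[(i)]
\item (Regression.) Under Assumption \ref{as:reg}, $\Delta_n\le Cr_n^\gamma\log n$.
In particular, $\Delta_n\le Cn^{-1/3}(\log n)^{4/3}$ for $\gamma=1$.
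\item (Density.) If $f$ and $-f'$ take values in $[1/C_0,C_0]$ and $f'$ is $\gamma$-H\"older with constant $C_0$, then $\Delta_n\le Cr_n^{\gamma'}\log n$.
\item (Dose-response.) Suppose that at least one of $\mu$ and $g$ is correct, that $(Z_i,\xi_i)$ satisfies Assumption \ref{as:reg}, and that $\max_i|\hat\xi_i-\xi_i|\le C_0\sqrt{(\log n)/n}$ with probability at least $1-\pi_n'$.
Then $\Delta_n\le C(r_n^{\gamma'}\log n+\pi_n')$.
\item Suppose that Assumption \ref{as:reg} holds without the H\"older conditions, and with the condition on $f'$ replaced by the requirement that $f$ be nondecreasing and $C_0$-Lipschitz.
Then, outside a set of designs of probability $C/n$, Theorem \ref{thm:bands} holds conditionally on the design with $\pi_n\le C/n$.
\end{enumerate}
\end{theorem}

The condition on $\hat\xi_i$ in (iii) is a high-level one, intended for smooth parametric working models with limits $\mu$ and $g$.
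One of the two may be misspecified, so the inference is doubly robust.
For $\gamma\ge1/2$, the rate in (ii) and (iii) is $n^{-1/6}(\log n)^{7/6}$.
The loss comes from a root-$n$ term shared by all locations, which we bound crudely.

\appendix

\section{Proofs}

We write $r=r_n$, $\ell=\ell_n$ and $\rho=\rho_n$, so that $r^3=(\log n)/n$ and $\ell^3=\log n$.
For the process in \eqref{eq:Pi}, let
\[
Q_{y,z}(x):=B(y+x)-B(y)+\frac{x^2}{2}-zx .
\]
Then $m_{X_0}(y,y+z)$ equals
\[
m_0(y,z):=\min_{x\ge0}Q_{y,z}(x)-\min_{x\le0}Q_{y,z}(x).
\]
The lemmas used below are collected in Appendix \ref{app:lemmas}.

\subsection{Proof of Theorem \ref{thm:anti}}

If $\tilde X(s)=X(-s)$, then $m_{\tilde X}(-t,-a)=-m_X(t,a)$.
It therefore suffices to treat the supremum, for which we use only the upper bound on $a$.
The margin is jointly continuous in $(t,a)$ and nonincreasing in $a$.
Hence replacing $a(t)$ by $a(t-)$ for $t>y_0$ leaves $M$ unchanged, and we assume that $a$ is left-continuous.
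Write $m_X(t,a(t))=U(t)-V(t)$, where
\begin{align*}
U(t)&:=\min_{s\ge t}\{X(s)-X(t)-a(t)(s-t)\},\\
V(t)&:=\min_{s\le t}\{X(s)-X(t)-a(t)(s-t)\}\le0 .
\end{align*}
Both $U$ and $U-V$ are left-continuous and upper semicontinuous, so $M$ is attained.

\paragraph{Step (i): Reduction to one location.}
Let $T$ be the largest $t\in[y_0,y_1]$ with $U(t)\ge-\varepsilon$, and let $T=y_0$ if there is none.
We claim that
\begin{equation}\label{eq:reduce}
|M|\le\varepsilon\quad\Longrightarrow\quad|U(T)-V(T)|\le\varepsilon .
\end{equation}
The upper bound is immediate.
If $U(T)\ge-\varepsilon$, the lower bound follows from $V\le0$.

Otherwise, $U<-\varepsilon$ everywhere and $T=y_0$.
Let $t$ attain $M$, and let $s^*\le t$ attain the minimum in $V(t)$.
Since $M\ge-\varepsilon$, we have
\begin{equation}\label{eq:sstar}
X(s)-X(s^*)-a'(s-s^*)\ge-\varepsilon\qquad\text{for all }s\ge s^*
\end{equation}
when $a'=a(t)$, and hence for every $a'\le a(t)$.
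If $s^*\ge y_0$, the choice $a'=a(s^*)$ gives $U(s^*)\ge-\varepsilon$, a contradiction.
Thus $s^*<y_0$, and \eqref{eq:sstar} with $a'=a(y_0)$ gives $m_X(y_0,a(y_0))\ge-\varepsilon$.
This proves \eqref{eq:reduce}.

\paragraph{Step (ii): The strong Markov property.}
For $t>y_0$, the event $\{T\ge t\}$ depends only on the increments of $X$ to the right of $t$.
So $T$ is a stopping time when time runs backwards from $y_1$, and $U(T)$ is known at that time.
The centered process is a deterministic time change of Brownian motion.
Hence, conditionally on $(T,U(T))$, the process
\[
Z(x):=X(T-x)-X(T)+a(T)x,\qquad x\ge0,\quad T-x\in J,
\]
is Gaussian with independent increments and variance rate at least $\nu$.
Its drift $a(T)-\vartheta(T-x)$ is at most $\kappa$ for $x\le2w$, and $V(T)=\min Z$.
By \eqref{eq:reduce}, it remains to bound the conditional probability that $\min Z\in[p,q]$ for a fixed interval with $q-p=2\varepsilon$.

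\paragraph{Step (iii): The minimum of $Z$.}
Suppose first that the minimum is attained at some $x\ge w$, so that $\min_{x\ge w}Z\in[p,q]$.
This variable is the sum of $Z(w)$ and an independent variable.
The event therefore has probability at most $2\varepsilon/\sqrt{2\pi\nu w}$.

Otherwise, $\chi:=\inf\{x:Z(x)\le q\}\le w$, and $Z(\chi+x)-Z(\chi)\ge-2\varepsilon$ for all $x\le w$.
Apply the strong Markov property at $\chi$ and measure time by the accumulated variance.
In this clock, the drift is at most $\beta:=\kappa/\nu$ and the horizon is at least $\tau:=\nu w$.
With $\Phi$ the standard normal distribution function, the probability of the event is thus at most
\begin{align*}
\bP\Big(\min_{y\le\tau}\{B(y)+\beta y\}\ge-2\varepsilon\Big)
&=\Phi\Big(\frac{\beta\tau+2\varepsilon}{\sqrt\tau}\Big)-e^{-4\beta\varepsilon}\,\Phi\Big(\frac{\beta\tau-2\varepsilon}{\sqrt\tau}\Big)\\
&\le\frac{4\varepsilon}{\sqrt{2\pi\tau}}+4\beta\varepsilon .
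\end{align*}
Adding the two bounds and using $6/\sqrt{2\pi}<4$ completes the proof. \qed

\subsection{Proof of Theorem \ref{thm:bands}}

Both estimators are nondecreasing.
Hence the events do not change if we replace $\overline a(t)$ by $\inf_{s\ge t}\overline a(s)$ and $\underline a(t)$ by $\sup_{s\le t}\underline a(s)$, which are nondecreasing.

Work on the event $\mathcal E$ of Lemma \ref{lem:rate}, on which both estimators are strictly within $Kr$ of $\theta$.
Truncating $\underline a$ and $\overline a$ to $[\theta-Kr,\theta+Kr]$ preserves their monotonicity and does not change either event on $\mathcal E$.

Define $M^+_F$ and $M^-_F$ as in Lemma \ref{lem:switch}.
On $\mathcal E$, we have $|M^\pm_{F_n}-M^\pm_{X_n}|\le\varepsilon:=2C_0r^3$.
By Lemma \ref{lem:switch}, the two events agree on $\mathcal E$ unless $|M^+_{X_n}|\le\varepsilon$ or $|M^-_{X_n}|\le\varepsilon$.
Theorem \ref{thm:anti} with $\nu=1/(C_0n)$, $w=r$ and $\kappa=(K+2C_0)r$ bounds the probability of this by
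\[
Cr^3\big(nr+\sqrt{n/r}\big)\le Cr\log n. \tag*{\qed}
\]

\subsection{Proof of Theorem \ref{thm:sup}}

Let $h(t):=\{v(t)/(nb(t)^2)\}^{1/3}$ and $A(t):=b(t)h(t)^2$.
Then $\sigma_n=bh$, $A^2=vh/n$ and $L_n=\int_\cI h^{-1}$.
Moreover, $h$ and $\sigma_n$ are of exact order $n^{-1/3}$, and $A$ is of exact order $n^{-2/3}$.
Let $\mathcal E$ be the event in Lemma \ref{lem:rate}, and choose a constant $K_0\ge10$ such that $S_n\le K_0\ell$ on $\mathcal E$.

\paragraph{Step (i): A common Brownian motion.}
Let $\bar A$ be the linear interpolation of $A$ on a uniform grid with mesh in $[r/2,r]$.
By the H\"older conditions, $\bar A/A=1+O(\rho)$ and $|\bar A'|/\bar A=O(\rho/r)$.
With $N(t):=X_n(t)-\int_0^t\theta$, define
\[
\Lambda(t):=\int_{t_0}^t\frac{v(s)}{n\bar A(s)^2}\,ds,\qquad
B(\Lambda(t)):=\int_{t_0}^t\frac{dN(s)}{\bar A(s)} .
\]
Then $B$ is a standard Brownian motion on $\Lambda([0,1])$, and we extend it independently to $\bR$.
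Since $\Lambda'=(1+O(\rho))/h$, the length $\bar L:=\Lambda(t_1)$ equals $L_n(1+O(\rho))$.
From now on, we work on $\mathcal E\cap\mathcal B$, where $\mathcal B$ is the event of Lemma \ref{lem:canonical} for this $B$ and $L=\bar L$.

\paragraph{Step (ii): Comparison of margins.}
Fix $t\in\cI$ and $|z|\le K_0\ell$, and put $a:=\theta(t)+z\sigma_n(t)$ and $y:=\Lambda(t)$.
Assumption \ref{as:local}(i) gives
\begin{equation}\label{eq:growth}
|\theta(s)-\theta(t)|\ge|s-t|/C_0-C_0r .
\end{equation}
Together with \eqref{eq:noise}, this yields
\[
F_n(s)-F_n(t)-a(s-t)\ge\frac{(s-t)^2}{2C_0}-Cr(|s-t|+r).
\]
The right-hand side is positive for $|s-t|\ge K_1r$ if the constant $K_1$ is large.
Hence both minima in $m_{F_n}(t,a)$ are attained in the window $|s-t|\le K_1r$.
By Lemma \ref{lem:canonical}(ii), after enlarging $K_1$, the minima in $m_0(y,z)$ are attained in the image of this window under $s\mapsto x:=\Lambda(s)-y$.

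In the window, $x=(1+O(\rho))(s-t)/h(t)=O(\ell)$ and
\begin{equation}\label{eq:linear}
\theta(s)-\theta(t)=b(t)(s-t)+O(\rho r).
\end{equation}
Therefore,
\[
\frac1{A(t)}\int_t^s\{\theta(s')-a\}\,ds'=\frac{x^2}2-zx+O(\rho\ell^2).
\]
Integration by parts and \eqref{eq:noise} give
\begin{align*}
B(y+x)-B(y)&=\frac{N(s)-N(t)}{\bar A(s)}+\int_t^s\{N(s')-N(t)\}\frac{\bar A'(s')}{\bar A(s')^2}\,ds'\\
&=\frac{N(s)-N(t)}{A(t)}+O(\rho\ell^2).
\end{align*}
Finally, $\{R_n(s)-R_n(t)\}/A(t)=O(\rho\ell^2)$ by Assumption \ref{as:local}(ii).
Adding these three relations shows that $\{F_n(s)-F_n(t)-a(s-t)\}/A(t)=Q_{y,z}(x)+O(\rho\ell^2)$ in the window.
Taking minima, we obtain, uniformly in $t$ and $z$,
\begin{equation}\label{eq:margins}
\Big|\frac{m_{F_n}(t,\theta(t)+z\sigma_n(t))}{A(t)}-m_0(\Lambda(t),z)\Big|\le\varepsilon:=C\rho\ell^2 .
\end{equation}

\paragraph{Step (iii): Conclusion.}
Let $S_0:=\sup_{[0,\bar L]}|\zeta|$.
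On $\mathcal E\cap\mathcal B$, both $S_n$ and $S_0$ lie in $[0,K_0\ell]$, so we need only consider $u$ in this range.
By \eqref{eq:margins} and Lemma \ref{lem:switch}, the events $\{S_n\le u\}$ and $\{S_0\le u\}$ agree unless
\[
\Big|\sup_{y\in[0,\bar L]}m_0(y,u)\Big|\le\varepsilon\qquad\text{or}\qquad\Big|\inf_{y\in[0,\bar L]}m_0(y,-u)\Big|\le\varepsilon .
\]
Theorem \ref{thm:anti} for $X_0$, with $\nu=w=1$ and $\kappa=u+2$, bounds the probability of this by $8\varepsilon(u+3)\le C\rho\log n$.
Thus $|\bP(S_n\le u)-\Pi(u;\bar L)|\le C(\rho\log n+\pi_n)$.
By Lemma \ref{lem:canonical}(iv), replacing $\bar L$ by $L_n$ costs $O(\rho)$. \qed

\subsection{Proof of Theorem \ref{thm:cover}}

We work on the intersection of $\mathcal E$ with the event in Assumption \ref{as:var}.

\paragraph{Step (i): The effective length.}
Let $\bar b_j$ and $\bar v_j$ be the averages of $b$ and $v$ over the $j$th cell, and let $\phi(b,v):=b^{2/3}v^{-1/3}$.
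Put $d_j:=\hat\theta(\tau_j)-\theta(0)-\int_0^{\tau_j}b$.
By Lemma \ref{lem:rate} and Assumption \ref{as:local}(i), $d_j=O(r)$.
Since $H$ is of exact order $\sqrt r$, a Taylor expansion gives
\begin{align*}
n^{-1/3}\hat L&=(1+O(\rho))\sum_jH\,\phi\Big(\bar b_j+\frac{d_j-d_{j-1}}H,\ \bar v_j\Big)\\
&=(1+O(\rho))\Big\{\sum_jH\phi(\bar b_j,\bar v_j)+\sum_j\partial_b\phi(\bar b_j,\bar v_j)(d_j-d_{j-1})+O\Big(\frac{r^2}{H^2}\Big)\Big\}.
\end{align*}
The first sum in braces is $n^{-1/3}L_n+O(H^{2\gamma})$, because the linear terms of the expansion around the cell averages integrate to zero.
By summation by parts, the second sum is $O(r+rkH^\gamma)=O(r^{(1+\gamma)/2})$.
All these errors are $O(r^\gamma)$.
Hence $L_-\le\hat L\le L_+$, where $L_\pm:=(1\pm C\rho)L_n$.

Since $u_\alpha$ is nondecreasing, $u_-\le\hat u\le u_+$ for the nonrandom numbers $u_\pm:=u_\alpha(L_\pm)$.
By Lemma \ref{lem:canonical}, $u_+\le10\ell$ and $\Pi(u_\pm;L_\pm)=1-\alpha+O(1/n)$.

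\paragraph{Step (ii): The coverage event.}
By \eqref{eq:band}, the band covers $\theta$ on $[0,1]$ if and only if
\[
-d^-(s)\le\hat\theta(s)-\theta(s)\le d^+(s)\qquad\text{for all }s\in\cI,
\]
where
\[
d^\pm(s):=\inf_{\delta>0:\ s\pm\delta\in[0,1]}\Big\{|\theta(s\pm\delta)-\theta(s)|+\hat c\sqrt{\frac{\hat v(s)}{n\delta}}\Big\}.
\]
If the increment of $\theta$ is replaced by $b(s)\delta$, then by \eqref{eq:identity} the infimum over $\delta>0$ is
\[
\hat u\,\sigma_n(s)\{\hat v(s)/v(s)\}^{1/3}=O(r),
\]
and it is approached at $\delta=O(r)$.
For a large constant $K_2$, \eqref{eq:growth} shows that the expression defining $d^\pm(s)$ exceeds this value when $\delta>K_2r$.
For $\delta\le K_2r$, the replacement costs $O(\rho r)$ as in \eqref{eq:linear}.
Therefore, uniformly in $s\in\cI$,
\begin{equation}\label{eq:d}
d^\pm(s)=\sigma_n(s)\{\hat u+O(\rho\ell)\}.
\end{equation}

\paragraph{Step (iii): Conclusion.}
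By \eqref{eq:d}, coverage is implied by $S_n\le u_--C\rho\ell$, and it implies $S_n\le u_++C\rho\ell$.
By Theorem \ref{thm:sup} and Lemma \ref{lem:canonical}(iii)--(iv), these two events have probabilities
\[
\Pi(u_\mp;L_\mp)+O(\rho\log n+\pi_n)=1-\alpha+O(\rho\log n+\pi_n).
\]
This proves \eqref{eq:cover}.
The half-width of the band based on $\hat b$ also satisfies \eqref{eq:d}, so the same argument applies to it.

For the width, take $s=t\mp r$ in \eqref{eq:band}.
Since $\hat c=O(\sqrt{\log n})$ and $\sqrt{(\log n)/(nr)}=r$, Lemma \ref{lem:rate} gives $\hat\theta^{\,\mathrm{up}}(t)-\hat\theta^{\,\mathrm{lo}}(t)\le Cr$. \qed

\subsection{Proof of Theorem \ref{thm:models}}

We verify the general assumptions, with $C_0$ replaced by a larger constant.
Unless stated otherwise, the stochastic bounds below fail with probability $O(1/n)$.

\paragraph{Part (i).}
Let $G$ be the distribution function of $Z_i$, and let $U_i:=G(Z_{(i)})$ be the resulting uniform order statistics.
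Bernstein's inequality for binomial counts and a union bound give
\begin{equation}\label{eq:design}
\max_i\Big|U_i-\frac in\Big|=O(r^{3/2}),\qquad
\max_{|j-i|\le nr+1}\Big|U_j-U_i-\frac{j-i}n\Big|=O(r^2).
\end{equation}
Condition on such a design, and set $b:=(f'/p)\circ G^{-1}$, $v:=\omega^2\circ G^{-1}$ and $\rho:=r^\gamma$.
Since $f(Z_{(j)})-f(Z_{(i)})=\int_{U_i}^{U_j}b$, Assumption \ref{as:local}(i) follows from \eqref{eq:design}.

The errors $\epsilon_i:=Y_{(i)}-f(Z_{(i)})$ are conditionally independent.
Put $v_i:=n\int_{J_i}v$ and $\tilde\epsilon_i:=\epsilon_i\sqrt{v_i}/\omega(Z_{(i)})$.
Lemma \ref{lem:strong}(i) provides a Brownian motion $W$ with
\[
\max_j\Big|\frac1n\sum_{i\le j}\tilde\epsilon_i-n^{-1/2}W\Big(\int_0^{j/n}v\Big)\Big|=O(r^3).
\]
The oscillation of the Brownian term between grid points is also $O(r^3)$.
Next, $\epsilon_i-\tilde\epsilon_i$ equals $\epsilon_i$ times a coefficient that is fixed given the design and is $O(\rho)$.
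By Bernstein's inequality, its sums over at most $nr+2$ consecutive indices are uniformly $O(\rho\sqrt{nr\log n})=O(n\rho r^2)$.
This proves Assumption \ref{as:local}(ii).

By Lemma \ref{lem:rate}, the residuals entering $\hat v$ on $\cI$ equal $\epsilon_i+O(r)$.
Truncate $\epsilon_i$ at a large multiple of $\log n$ and apply Bernstein's inequality to the squares.
This shows that the average of $\epsilon_i^2$ over $|i/n-t|\le r$ is $v(t)+O(r^\gamma)$, uniformly in $t\in\cI$.
Assumption \ref{as:var} follows by the Cauchy--Schwarz inequality.
Now apply Theorem \ref{thm:cover} and integrate over the design.

\paragraph{Part (ii).}
Take $b=-f'$ and $v=f$, so that Assumption \ref{as:local}(i) is immediate.
The interpolation changes the empirical distribution function by at most $1/n$.
Apply Lemma \ref{lem:strong}(ii), and write the negative of the Brownian bridge as $W(x)-xW(1)$.
This gives
\[
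R_n(t)=-n^{-1/2}W(1)\int_0^tf+O(r^3).
\]
Since $|W(1)|=O(\sqrt{\log n})$, the increments of $R_n$ over distance $r$ are $O(r^{5/2})$.
So Assumption \ref{as:local}(ii) holds with $\rho=r^{\gamma'}$, and Assumption \ref{as:var} follows from Lemma \ref{lem:rate}.

\paragraph{Part (iii).}
Apply the argument of part (i) to $(Z_i,\xi_i)$.
On the stated event, replacing $\xi_i$ by $\hat\xi_i$ changes the increments of $F_n$ over distance $r$ by $O(r^{5/2})$.
Thus Assumption \ref{as:local} holds with $\rho=r^{\gamma'}$.
By Lemma \ref{lem:rate}, the residuals are still $\epsilon_i+O(r)$, which gives Assumption \ref{as:var}.
The conditional probability that the stated event fails enters $\pi_n$ additively, and its mean over the design is at most $\pi_n'$.

\paragraph{Part (iv).}
The function $f\circ G^{-1}$ is Lipschitz, so \eqref{eq:design} gives the first part of Assumption \ref{as:lip}.
For the second, let $v=\omega^2(Z_{(i)})$ on $J_i$ and apply Lemma \ref{lem:strong}(i) directly to the $\epsilon_i$. \qed

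\subsection{Proof of the claim in Remark \ref{rem:sharp}}\label{app:sharp}

Let $n$ be even, and let the $Y_i$ be independent Bernoulli variables with means $\theta_i=1/4+(i-1/2)/(2n)$.
Define $F_n$ as in Section \ref{sec:illustration}, with $\theta=\theta_i$ and $v=\theta_i(1-\theta_i)$ on $J_i$, and let $1/2\in\cI$.
Assumption \ref{as:lip} holds by Lemma \ref{lem:strong}(i).

The two sequences $2n\{F_n(1/2\pm j/n)-F_n(1/2)\mp j/(2n)\}$, $0\le j\le n/2$, are i.i.d.\ walks with steps $\pm1$ and mean $j^2/(2n)$.
Let $I$ and $I'$ be their minima.
The first step shows that $\bP(I<0)\ge1/4$.
Kolmogorov's inequality, applied on $j\le n^{2/3}$ and on dyadic ranges beyond, gives
\[
\bP(I<-Kn^{1/3})\le\frac1{K^2}+\sum_{l\ge0}\frac{2^{l+1}}{(K+4^l/2)^2}\le\frac18
\]
for a large constant $K$.
By the Cauchy--Schwarz inequality, $\bP(I=I'<0)\ge(64Kn^{1/3})^{-1}$, and on this event $\hat\theta(1/2)=1/2$.
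In contrast, $\hat\theta^\circ(1/2)=1/2$ forces $m_{X_n}(1/2,1/2)=0$, which has probability zero by Theorem \ref{thm:anti}.
The claim follows by taking $\underline a=\overline a=1/2$ at $t=1/2$ and imposing no restriction elsewhere. \qed

\section{Lemmas}\label{app:lemmas}

\begin{lemma}\label{lem:switch}
Let $F$ be continuous on a compact interval, or on $\bR$ with $F(s)/|s|\to\infty$.
At interior points $t$, $m_F(t,a)>0$ implies $D_F(t)>a$, and $m_F(t,a)<0$ implies $D_F(t)<a$.
Consequently, for functions $\underline a,\overline a$ on a set of interior points, and with
\[
M^+_F:=\sup_tm_F(t,\overline a(t)),\qquad M^-_F:=\inf_tm_F(t,\underline a(t)),
\]
we have
\[
\{M_F^+<0<M_F^-\}\subset\{\underline a\le D_F\le\overline a\}\subset\{M_F^+\le0\le M_F^-\}.
\]
\end{lemma}

\begin{proof}
The minimizers of the convex minorant of $s\mapsto F(s)-as$ form the convex hull of the minimizers of that function.
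If the margin is positive, this compact set lies strictly to the left of $t$, so the left derivative $D_F(t)-a$ is positive.
If the margin is negative, the set lies strictly to the right of $t$, and $D_F(t)-a$ is negative.
\end{proof}

\begin{lemma}\label{lem:canonical}
Let $n\ge3$ and $0<L\le n$.
\begin{enumerate}[(i)]
\item The event $\mathcal B$ that $|B(y+x)-B(y)|\le\ell(|x|+4\ell)$ for all $y\in[0,L]$ and $x\in\bR$ has probability at least $1-8/n$.
\item On $\mathcal B$, $\sup_{[0,L]}|\zeta|\le10\ell$.
Moreover, for $y\in[0,L]$ and $|z|\le K\ell$, the minima in $m_0(y,z)$ are attained in $|x|\le(2K+6)\ell$.
\item For all $u\in\bR$ and $\eta>0$, $\Pi(u+\eta;L)-\Pi(u;L)\le C\eta\ell^2+8/n$.
\item For all $u\in\bR$ and $L'>L$, $0\le\Pi(u;L)-\Pi(u;L')\le(L'-L)/L$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We have $\bP(B(x)>\ell x+\ell^2\text{ for some }x\ge0)=e^{-2\ell^3}=n^{-2}$.
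Apply this with both signs and in both directions at each of the at most $2n$ points $j\ell\in[0,L]$, $j=0,1,\dots$, and use the triangle inequality.

(ii) On $\mathcal B$, $Q_{y,z}(x)\ge x^2/2-(K+1)\ell|x|-4\ell^2$, which is positive for $|x|\ge(2K+6)\ell$.
Since $Q_{y,z}(0)=0$, the second claim follows.
For $z=10\ell$, we have $Q_{y,z}(\ell)\le-4.5\ell^2$, while $Q_{y,z}(x)\ge-4\ell^2$ for $x\le0$.
So $m_0(y,10\ell)<0$ and $\zeta(y)<10\ell$.
The lower bound is symmetric.

(iii) Let $S_0:=\sup_{[0,L]}|\zeta|$.
By (ii), we may assume that $-\ell\le u<u+\eta\le10\ell$.
Put $M^+(u):=\sup_ym_0(y,u)$ and $M^-(u):=\inf_ym_0(y,-u)$.
On $\mathcal B$, each of these changes by at most $52\ell\eta$ when $u$ is replaced by $u+\eta$.
If $u<S_0\le u+\eta$, Lemma \ref{lem:switch} gives $M^+(u+\eta)\le0\le M^-(u+\eta)$, together with $M^+(u)\ge0$ or $M^-(u)\le0$.
Hence $|M^+(u)|$ or $|M^-(u)|$ is at most $52\ell\eta$.
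Now apply Theorem \ref{thm:anti} with $\nu=w=1$ and $\kappa=12\ell$.

(iv) The process $\zeta$ is stationary because $B$ has stationary increments.
With $\delta:=L'-L$, the function
\[
q(x):=\Pi(u;x)-\Pi(u;x+\delta)=\bP\Big(\sup_{[-x,0]}|\zeta|\le u,\ \sup_{(0,\delta]}|\zeta|>u\Big)
\]
is therefore nonincreasing in $x\ge0$.
Thus $(\lfloor L/\delta\rfloor+1)\,q(L)\le\sum_{j=0}^{\lfloor L/\delta\rfloor}q(j\delta)\le1$.
\end{proof}

\begin{lemma}\label{lem:rate}
Suppose that Assumption \ref{as:embed} holds together with Assumption \ref{as:lip} or \ref{as:local}.
There are a constant $K$ and an event $\mathcal E$ of probability at least $1-\pi_n-8/n$ on which the assumed bound on $R_n$ holds and, for both $F=F_n$ and $F=X_n$,
\begin{equation}\label{eq:noise}
\Big|F(s)-F(t)-\int_t^s\theta\Big|\le Cr(|s-t|+r)\qquad\text{for all }s,t\in[0,1],
\end{equation}
and $|D_F-\theta|<Kr$ on $[r,1-r]$.
\end{lemma}

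\begin{proof}
Lemma \ref{lem:canonical}(i), applied to the Brownian motion $y\mapsto n^{1/6}W(n^{-1/3}y)$, gives \eqref{eq:noise} for $X_n$.
Under either assumption, the increments of $R_n$ over distance $r$ are $O(r^2)$, so \eqref{eq:noise} also holds for $F_n$.
Either assumption also gives $\theta(t+r)-\theta(t)\le2C_0r$.

Let $a=\theta(t)+Kr$ and $s'=t+r$.
For every $s\le t$, the monotonicity of $\theta$ and \eqref{eq:noise} give
\[
F(s')-F(s)-a(s'-s)\le(s'-s)\,r\,(2C_0+2C-K),
\]
which is negative if $K$ is large.
Hence $m_F(t,a)<0$ and $D_F(t)<a$.
The lower bound is symmetric.
\end{proof}

The last lemma records two published strong approximations in the form that we use.

\begin{lemma}\label{lem:strong}
\hfill
\begin{enumerate}[(i)]
\item (Sakhanenko, 1984.) Let $\epsilon_1,\dots,\epsilon_n$ be independent and centered, with $\bE\epsilon_i^2\ge1/C_0$ and $\bE e^{|\epsilon_i|/C_0}\le C_0$.
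They can be coupled with independent centered normal variables $\eta_i$ with the same variances so that $\max_j|\sum_{i\le j}(\epsilon_i-\eta_i)|\le C\log n$ with probability at least $1-1/n$.
\item (Koml\'os, Major and Tusn\'ady, 1975.) The empirical distribution function $\mathbb G_n$ of $n$ uniform variables can be coupled with a Brownian bridge $\mathbb B$ so that $\sup_x|\mathbb G_n(x)-x-n^{-1/2}\mathbb B(x)|\le C(\log n)/n$ with probability at least $1-1/n$.
\end{enumerate}
\end{lemma}

\end{document}
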